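\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\loctitle}[1]{\par\medskip\noindent\textit{#1}\nopagebreak\par\smallskip}

\title[Glued cells, uniformization and quasiconvexity]{Glued cells, uniformization and quasiconvexity in planar elasticity}
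\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article concerns the energy $\int W(Du)$ of planar deformations when $W(A)$ blows up as $\det A$ tends to $0$. We assume that $W$ grows like $|A|^p+(\det A)^{-a}$ with $2/p+1/a\leq1$, or has a more general growth involving the distortion. First, we prove that Morrey's quasiconvexity is necessary and sufficient for weak lower semicontinuity. Minimizers therefore exist, which solves, in the plane and for these growths, the first problem in Ball's list of open problems in elasticity. Second, when $W$ is not quasiconvex, we prove that the relaxed energy is the integral of its quasiconvex envelope. Both results come from a construction of injective maps in which explicit cells are glued into a cylinder and the cylinder is mapped conformally onto the region to be filled.
\end{abstract}

\maketitle
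\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Since the work of Morrey \cite{Mo}, quasiconvexity has been known to govern the weak lower semicontinuity of
\[ I(u)=\int_\Omega W(Du) \]
when $W$ is finite and has polynomial growth; see also \cite{AF}, and \cite{Da} for relaxation. The densities of nonlinear elasticity are not of this kind. They are infinite when $\det A\leq0$ and tend to infinity as $\det A\to0^+$. Whether quasiconvexity still yields minimizers is Problem~1 of Ball's list \cite{Ba2}. It is posed there in dimension three, and to our knowledge it has remained open in dimension two.

The classical proof modifies a map near the boundary of a small ball so as to make it affine there. This is done by a convex combination, which destroys the sign of the determinant. Earlier results avoid the difficulty by strengthening the hypothesis on $W$ or by changing the class of maps:
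\begin{itemize}
\item Ball (1977) for polyconvex densities \cite{Ba1};
\item Ball and Murat (1984), who give a necessary condition \cite{BM}, and Kristensen (2015), who works with the stronger notion of closed quasiconvexity \cite{Kr};
\item Koumatos, Rindler and Wiedemann (2016) for exponents below the dimension, where maps may be discontinuous \cite{KRW};
\item Conti and Dolzmann (2015), who identify the relaxed energy when the quasiconvex envelope is polyconvex \cite{CD};
\item Bene\v sov\'a and Kru\v z\'ik (2016), and Bene\v sov\'a and Kampschulte (2015), for planar sequences that are uniformly bi-Lipschitz or uniformly quasiconformal \cite{BKr,BKa};
\item Astala, Faraco, Guerra, Koski and Kristensen (2024), in the plane, under a strengthening of Morrey's condition called principal quasiconvexity \cite{AFGKK}.
\end{itemize}
We prove that in the plane Morrey's condition is enough, as soon as $W$ is comparable to
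\[ 1+|A|^p+|A^{-1}|^q\det A+(\det A)^{-a},\qquad p\geq2,\quad q\geq2,\quad a>0. \]
If $2/p+1/a\leq1$, the third term can be omitted. No injectivity is imposed on the maps. The precise statements, including the relaxation formula, are in Section~\ref{sec:statement}.

The method bears some resemblance to the way Ch\'eritat and Tahar solve the Beltrami equation \cite{CT}. They cut the source into cells, send each cell to a model cell by an elementary map, glue the models and uniformize. Injectivity is then supplied by the uniformization, whose departure from a similarity is recorded by a Christoffel symbol. Our construction goes in the opposite direction. The region to be filled is given, its uniformization dictates the model cells, and the unknowns are the shapes of the source cells. We choose these shapes one by one to balance stretching against compression. The Schwarz--Christoffel formula and the holomorphic dependence proved in \cite{CT} are not needed.

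Several other ingredients have a history. Extending a boundary map as a conformal map composed with an auxiliary homeomorphism goes back to Tukia \cite{Tu}, and Kovalev \cite{Ko} obtained linear Lipschitz bounds for such extensions from harmonic measure. Dyadic constructions of Sobolev extensions are due to Koski and Onninen \cite{KO}. Using an extension theorem as a cut-off is the idea of \cite{BKr,BKa}, and the Stoilow factorization is already central in \cite{AFGKK}. The separation into good and bad regions follows \cite{DP,HP}, and the blow-up argument follows \cite{FM}.

\loctitle{Structure and content of the article}

Part~\ref{part:glue} contains the gluing construction. Given a ring with parametrized boundary curves, it produces a homeomorphism onto the ring whose energy is bounded by an explicit sum over the cells (Proposition~\ref{prop:ring}).

\medskip

Part~\ref{part:lsc} states the theorems and applies the construction twice. Section~\ref{sec:cut} joins a map to a nearby affine map at negligible cost. Section~\ref{sec:fill} replaces a map inside a disk by a locally bi-Lipschitz one, losing at most a constant factor in energy. Section~\ref{sec:density} combines the two to reduce test maps of finite energy to Lipschitz ones, and Section~\ref{sec:end} concludes. Three routine verifications are placed in an appendix.

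\part{Gluing cells into a ring}\label{part:glue}

\section{Definitions and basic properties}\label{sec:def}

We introduce the model energy and recall what is known about the maps on which it is finite.

\subsection{The model energy}

We identify $\R^2$ with $\C$ and write $\D$ for the unit disk, $\D_r=r\D$, and $D(z,r)=z+\D_r$. Matrices carry the operator norm, so that $|A^{-1}|=|A|/\det A$ when $\det A>0$. Fix $p\geq2$, $q\geq2$ and $a>0$, and let
\[ \Lambda(A)=1+|A|^p+|A^{-1}|^q\det A+(\det A)^{-a} \]
if $\det A>0$, and $\Lambda(A)=+\infty$ otherwise. The notations $\lesssim$ and $\approx$ hide constants that depend only on $p,q,a$, unless stated otherwise. Multiplying $A$ on either side by matrices from a compact subset of $GL^+(2,\R)$ changes $\Lambda(A)$ by a bounded factor.

Two auxiliary exponents will appear:
\begin{equation}\label{eq:exp}
\beta=\frac a{p+a},\qquad q_0=\frac{p(1+a)}{p+a}=1+\beta(p-1)=(1+a)(1-\beta).
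\end{equation}
Since $q_0/p+(q_0-1)/a=1$, Young's inequality gives
\[ |A^{-1}|^{q_0}\det A\leq|A|^p+(\det A)^{-a}. \]
Replacing $q$ by $\max(q,q_0)$ thus changes $\Lambda$ by a bounded factor, and \emph{we assume from now on that $q\geq q_0$}. The inequality $q_0\geq2$ is equivalent to $2/p+1/a\leq1$. In that case one may take $q=q_0$, and then $\Lambda\approx1+|A|^p+(\det A)^{-a}$.

\subsection{Maps of finite energy}

Let $E(u;U)=\int_U\Lambda(Du)$. A map $u\in W^{1,p}_\loc(U;\R^2)$ has \emph{finite energy} if $E(u;U)<\infty$. Its Jacobian is then positive almost everywhere and its distortion $|Du|^2/\det Du$ is integrable. We use the following known facts, for which \cite{HK2} is a general reference.
\begin{itemize}
\item On each component of $U$, the map $u$ is a homeomorphism followed by a non-constant holomorphic function \cite{IS}. In particular it is continuous and open, hence differentiable almost everywhere by the Gehring--Lehto theorem.
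\item If $u$ is injective, then $u^{-1}\in W^{1,2}_\loc$ \cite{HK1}. Both $u$ and $u^{-1}$ preserve null sets, and a change of variable gives $\int_{u(U)}|D(u^{-1})|^q\leq E(u;U)$.
\end{itemize}

Let $h$ be injective of finite energy and let $V$ be an open subset of its image. Denote by $M$ the Hardy--Littlewood maximal function of $|D(h^{-1})|\,1_V$. The maximal theorem \cite{St} gives
\begin{equation}\label{eq:max}
\int_\C M^q\lesssim E(h;h^{-1}(V)).
\end{equation}
If $D(y_0,2\rho)\subset V$, then the diameter of $h^{-1}(D(y_0,\rho))$ is at most the length of $h^{-1}(\partial D(y_0,s))$ for each $s\in(\rho,2\rho)$. Averaging over $s$ gives
\begin{equation}\label{eq:osc}
\diam h^{-1}(D(y_0,\rho))\lesssim\rho\,M(y)\qquad\text{whenever }|y-y_0|\lesssim\rho.
\end{equation}

\begin{lemma}\label{lem:inj}
Let $v_j$ be maps with bounded energies on $\D$ that converge in $L^1$ to a linear map $A$. Then $\det A>0$ and the convergence is locally uniform. For each $\rho<1$, the map $v_j$ is injective on $\D_\rho$ for $j$ large.
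\end{lemma}
\begin{proof}
In Section~\ref{app:inj}.
\end{proof}

\section{The cells of a ring}\label{sec:cells}

In this section we uniformize a ring, cut the resulting cylinder into model cells, and relate the size of each cell to the boundary curves.

Let $\cA\subset\C$ be a ring bounded by two disjoint Jordan curves. Let $\gamma_0$ and $\gamma_1$ be injective anticlockwise parametrizations by $\R/\Z$, of class $W^{1,p}$, of the outer and inner curves. There are $H>0$ and a conformal map
\[ \Phi:\{w\in\C/\Z:\ 0<\Im w<H\}\longrightarrow\cA \]
which extends to a homeomorphism of the closures and sends $\R/\Z$ to the outer curve. We assume $H\leq H_0$ and let constants depend on $H_0$, which will be universal in both applications. We also write $\Phi$ for the lift to the strip. The boundary correspondences are increasing homeomorphisms $\psi_0,\psi_1$ of $\R$, commuting with $s\mapsto s+1$, such that
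\[ \gamma_0(\psi_0(s))=\Phi(s),\qquad \gamma_1(\psi_1(s))=\Phi(s+iH). \]
Each is defined up to the addition of an integer.

Let $N=\lceil100(1+1/H)\rceil$ and $\ell_n=2^{-n}/N$ for $n\geq0$, so that $100\ell_0\leq H\lesssim\ell_0$. An \emph{interval of level $n$} is an interval $I=[k\ell_n,(k+1)\ell_n]$ with $k\in\Z$. We write $3I$, $5I$, etc.\ for its concentric dilates. The cylinder is tiled by three kinds of cells:
\begin{itemize}
\item the \emph{outer cells} $I\times[\ell_{n+1},\ell_n]$, with $I$ of level $n$;
\item the \emph{inner cells}, which are their mirror images under $w\mapsto\bar w+iH$;
\item the \emph{middle cells} $I\times[\ell_0,H-\ell_0]$, with $I$ of level $0$.
\end{itemize}
For a cell $B$ we set $d_B=\diam\Phi(B)$.

\begin{lemma}\label{lem:cells}
Let $B$ be a cell, with interval $I$ of level $n$.
\begin{enumerate}
\item On $B$ we have $|\Phi'|\approx d_B/\ell_n$ and $\dist(\Phi,\partial\cA)\approx d_B$. The area of $\Phi(B)$ is $\approx d_B^2$. Cells that touch have comparable values of $d_B$.
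\item\label{it:arc} If $B$ is outer and $I'\subset3I$ is an interval of length at least $\ell_n/4$, then $d_B\lesssim\int_{\psi_0(I')}|\gamma_0'|$.
\item\label{it:cut} If $B$ is outer, there is an arc in the strip from $\xi_-$ to $\xi_+$, where $3I\subset[\xi_-,\xi_+]\subset5I$, whose image $\omega_B$ is a crosscut of $\cA$. Together with $\Phi([\xi_-,\xi_+])$ it bounds a subdomain of $\cA$.
\item\label{it:mid} If $B$ is a middle cell, there is an arc in the strip from $I$ to $I+iH$ whose image $\omega_B$ is a crosscut of $\cA$.
\end{enumerate}
The crosscuts $\omega_B$ have length $\lesssim d_B$ and lie within distance $\lesssim d_B$ of $\Phi(B)$. Points \eqref{it:arc} and \eqref{it:cut} also hold for inner cells, with $\gamma_1$, $\psi_1$ and the line $\R+iH$.
\end{lemma}
\begin{proof}
In Section~\ref{pf:cells}.
\end{proof}

\section{The gluing}\label{sec:ring}

We now state the construction on which the article rests.

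Define the \emph{span} $t_B$ of an outer cell as the length of $\psi_0(3I)$, and that of an inner cell as the length of $\psi_1(3I)$. Fix a number $\kappa$ which is at least all these spans and at least $\sup|\psi_1-\psi_0|$. Set $t_B=\kappa$ for the middle cells.

\begin{proposition}\label{prop:ring}
There are a $4$-Lipschitz function $F:\R/\Z\to(0,5\kappa]$ and a homeomorphism $g$ from
\[ S=\{(x,y)\in\R/\Z\times\R:\ 0\leq y\le F(x)\} \]
onto $\overline\cA$, locally bi-Lipschitz in the interior, such that $g(x,0)=\gamma_0(x)$, $g(x,F(x))=\gamma_1(x-2\kappa)$ and
\begin{equation}\label{eq:ring}
E(g;S)\lesssim\kappa\Big(1+\int_0^1|\gamma_0'|^p+\int_0^1|\gamma_1'|^p\Big)+\sum_Bd_B^2\big(1+(t_B/d_B)^q\big).
\end{equation}
Moreover, if $B$ is an outer cell with interval $I$, then almost everywhere on $g^{-1}(\Phi(B))$
\begin{equation}\label{eq:pointwise}
|Dg|\lesssim\|\gamma_0'\|_{L^\infty(\psi_0(3I))}+(t_B/d_B)^\beta,\qquad|(Dg)^{-1}|\lesssim t_B/d_B,
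\end{equation}
and likewise for inner cells with $\gamma_1$ and $\psi_1$.
\end{proposition}
\begin{proof}
In Section~\ref{pf:ring}.
\end{proof}

\begin{remark}
The source cell sent to $\Phi(B)$ will be a brick, whose length $t$ is imposed by the boundary data and whose thickness $\tau$ is ours to choose. Write $d=d_B$. A thin brick is strongly stretched, at a cost of about $t\,d^p\tau^{1-p}$. A thick brick is strongly compressed, at a cost of about $(t\tau)^{1+a}d^{-2a}$. The two balance for $\tau=d(d/t)^\beta$, and both then equal $d^2(t/d)^{q_0}$. The work consists in stacking such bricks without creating steep slopes. This is why the height $F$ cannot be prescribed.
\end{remark}

\section{Proofs}

We prove here the statements of the two preceding sections.

\subsection{Proof of Lemma~\ref{lem:cells}}\label{pf:cells}

The map $\Phi$ is injective on every disk of radius less than $1/2$ in the strip. By Koebe's distortion theorem, the Christoffel symbol $\Phi''/\Phi'$ is $O(1/\ell_n)$ on $B$ and on the cells that touch it. Together with the one-quarter theorem, this gives the first point, except for the upper bound on the distance to $\partial\cA$. That bound will follow from \eqref{it:cut} and \eqref{it:mid}.

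We use Corollary~4.18 of \cite{Po}, which states the following. Let $f$ map $\D$ conformally into $\C$, let $z\in\D$, and consider a boundary arc of harmonic measure at least $\alpha>0$ seen from $z$. Then some hyperbolic geodesic from $z$ to a point of this arc has an image of length at most $C(\alpha)\dist(f(z),\partial f(\D))$.

Let $B$ be outer and let $w$ be the midpoint of its top side. The map $\Phi$ is injective on the rectangle $P=9I\times[0,4\ell_n]$, and $\dist(\Phi(w),\partial\Phi(P))\approx d_B$. Every subinterval of $5I$ of length at least $\ell_n/4$ has harmonic measure $\gtrsim1$ in $P$ seen from $w$. Applying the corollary in $P$ to the two components of $5I\setminus3I$ gives \eqref{it:cut}. For \eqref{it:mid}, take such a geodesic to $I$ and another to $I+iH$, join their starting points by a vertical segment, and extract a simple arc.

For \eqref{it:arc}, pick $\zeta\in\Phi(I')$ and apply the corollary to $f=1/(\Phi-\zeta)$. Both $|f(w)|$ and $\ell_n|f'(w)|$ are $\lesssim1/d_B$. Hence some $\xi\in I'$ satisfies $|f(\xi)|\lesssim1/d_B$, so that $\diam\Phi(I')\gtrsim d_B$. Since $\Phi(I')=\gamma_0(\psi_0(I'))$, the claim follows. \qed

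\subsection{Proof of Proposition~\ref{prop:ring}}\label{pf:ring}

Until Section~\ref{pf:middle} we write $\psi=\psi_0$ and $\gamma=\gamma_0$. When $x$ and $n$ are given, $I$ is the interval of level $n$ such that $x\in\psi(I)$, and $B$ is the corresponding outer cell. We set $d=d_B$ and let $t$ be the length of $\psi(I)$.

\subsubsection{The heights}

Define $T_n(x)>0$ by
\[ \psi^{-1}(x+T_n(x))-\psi^{-1}(x-T_n(x))=\ell_n. \]
The functions $T_n$ are periodic and $1$-Lipschitz, and they decrease uniformly to $0$. We have $[x-T_n(x),x+T_n(x)]\subset\psi(3I)$, so $T_n(x)\leq t_B\leq\kappa$.

Let $\Gamma_n=T_n-T_{n+1}$. The set
\[ Z_n(x)=\{x':\ T_{n+1}(x)\leq|x'-x|\leq T_n(x)\} \]
consists of two intervals of length $\Gamma_n(x)$, whose preimages under $\psi$ have total length $\ell_n/2$. Lemma~\ref{lem:cells}\eqref{it:arc} applies to one of these preimages. With H\"older's inequality we get
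\begin{equation}\label{eq:Z}
d\lesssim\int_{Z_n(x)}|\gamma'|,\qquad d^p\,\Gamma_n(x)^{1-p}\lesssim\int_{Z_n(x)}|\gamma'|^p.
\end{equation}

Let $\delta_n$ be the step function equal to $d(d/t)^\beta$ on $\psi(I)$, the intervals being taken half-open. We claim that there are periodic $1$-Lipschitz functions $f_n$, with $0\leq f_n\leq T_n$, whose gaps $e_n=f_n-f_{n+1}$ satisfy
\begin{equation}\label{eq:gap}
\min\big(\Gamma_n(x),\,d(d/t_B)^\beta\big)\lesssim e_n(x)\leq\delta_n(x).
\end{equation}
Start from $f_m=0$ for a large $m$, and define downwards
\[ f_n(x)=\min\Big(T_n(x),\ \inf_{x'\in\R}\big(f_{n+1}(x')+\delta_n(x')+|x-x'|\big)\Big). \]
This function is periodic and $1$-Lipschitz. The choice $x'=x$ gives the upper bound in \eqref{eq:gap}.

For the lower bound, note first that $T_n-f_{n+1}\geq\Gamma_n$. The points $x'$ with $|x-x'|\geq T_n(x)$ do not affect the minimum. The others lie in $\psi(3I)$, where $\delta_n\gtrsim d(d/t_B)^\beta$, and they satisfy $f_{n+1}(x')+|x-x'|\geq f_{n+1}(x)$. So \eqref{eq:gap} holds for $n<m$. We let $m\to\infty$ and extract a limit by the Arzel\`a--Ascoli theorem.

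\subsubsection{The outer cells}

Let $s_n$ be the homeomorphism of $\R$ that agrees with $\psi^{-1}$ at the points $\psi(k\ell_n)$ and is affine in between. For $\theta\in[0,1]$ and
\[ y=(1-\theta)f_{n+1}(x)+\theta f_n(x), \]
we set $g(x,y)=\Phi(w)$, where
\[ w=(1-\theta)\big(s_{n+1}(x)+i\ell_{n+1}\big)+\theta\big(s_n(x)+i\ell_n\big). \]
The map $(x,y)\mapsto w$ sends the brick $\{x\in\psi(I),\ f_{n+1}\leq y\leq f_n\}$ homeomorphically onto $B$. The definitions agree on the common sides of the bricks. Since $f_n\to0$ and $s_n\to\psi^{-1}$ uniformly, $g$ extends continuously by $g(x,0)=\gamma(x)$.

Let $I'$ be the half of $I$ such that $x\in\psi(I')$, and let $t'$ be the length of $\psi(I')$. In the coordinates $(x,\theta)$ we have
\[ \ell_n/t\lesssim\partial_x\Re w\lesssim\ell_n/t',\qquad|\partial_\theta\Re w|\leq\ell_n,\qquad\Im w=(1+\theta)\ell_n/2. \]
As a function of $(x,y)$, the parameter $\theta$ satisfies $\partial_y\theta=1/e_n$ and $|\partial_x\theta|\leq1/e_n$. Since $|\Phi'|\approx d/\ell_n$ and $e_n\leq t_B$, it follows that
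\begin{equation}\label{eq:brick}
|Dg|\lesssim\frac d{t'}+\frac d{e_n},\qquad\det Dg\gtrsim\frac{d^2}{t\,e_n},\qquad|(Dg)^{-1}|\lesssim\frac{t_B}d.
\end{equation}
By Lemma~\ref{lem:cells}\eqref{it:arc}, the ratio $d/t'$ is bounded by a constant times the mean of $|\gamma'|$ on $\psi(I')$. With \eqref{eq:Z} and \eqref{eq:gap}, this proves \eqref{eq:pointwise}.

We now integrate \eqref{eq:brick}. The area of $\{0\le y\le f_0\}$ is at most $\kappa$, and there are four other contributions.

\emph{The term $d/t'$.} It is $\lesssim m(x)$, where $m$ is the one-dimensional maximal function of $|\gamma'|$. Since $\sum_ne_n=f_0\leq\kappa$, its contribution to $\int|Dg|^p$ is
\[ \lesssim\kappa\int_0^1m^p\lesssim\kappa\int_0^1|\gamma'|^p. \]

\emph{The term $d/e_n$.} By \eqref{eq:gap}, its contribution on one brick is
\[ \int_{\psi(I)}d^pe_n^{1-p}\lesssim\int_{\psi(I)}d^p\,\Gamma_n^{1-p}+d^2(t_B/d)^{1+\beta(p-1)}. \]
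The last exponent is $q_0$. For fixed $x$, the sets $Z_n(x)$ have disjoint interiors and lie in $[x-\kappa,x+\kappa]$. So, by \eqref{eq:Z}, the integrals on the right add up over all bricks to
\[ \lesssim\int_0^1\int_{x-\kappa}^{x+\kappa}|\gamma'(x')|^p\,dx'\,dx=2\kappa\int_0^1|\gamma'|^p. \]

\emph{The Jacobian.} Since $e_n\leq\delta_n$, the integral of $(\det Dg)^{-a}$ on a brick is
\[ \lesssim(t\delta_n)^{1+a}d^{-2a}=d^2(t/d)^{q_0}. \]

\emph{The inverse.} The integral of $|(Dg)^{-1}|^q\det Dg$ on a brick is $\lesssim d^2(t_B/d)^q$.

As $q_0\leq q$, all of these are bounded by the right-hand side of \eqref{eq:ring}.

\subsubsection{The middle cells}\label{pf:middle}

For $j=0,1$, let $X_j$ agree with $\psi_j$ on $\ell_0\Z$ and be affine in between. Thus $X_0=s_0^{-1}$, and the function $\Delta=X_1+2\kappa-X_0$ takes its values in $[\kappa,3\kappa]$. For a middle cell $B$ with interval $I$, let $t_j$ be the length of $\psi_j(I)$ and put
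\[ \tau_B=\min\big(t_0,\,t_1,\,d_B(d_B/\kappa)^\beta\big). \]
Let $\tau:\R\to\R$ be continuous and affine on each interval $I$ of level $0$, with increment $\tau_B$ there. Consider the injective map
\[ (s,\theta)\in\R\times[0,1]\longmapsto\big(X_0(s)+\theta\Delta(s),\,-\tau(s)\big). \]
It lays the cells on one another like shingles. Its image is the region between the graphs of $-\tau(X_0^{-1}(x))$ and $-\tau(X_1^{-1}(x-2\kappa))$. Both functions are $1$-Lipschitz, and the second exceeds the first by a positive amount, at most $3\kappa$, because $\tau'\leq X_0'$.

Follow this map by the shear
\[ (x,y)\mapsto\big(x,\ y+\tau(X_0^{-1}(x))+f_0(x)\big), \]
which is uniformly bi-Lipschitz. The composition commutes with the unit translations in $s$ and $x$. Its image is a region $f_0\leq y\leq F_1$, with $F_1$ periodic, $3$-Lipschitz and at most $4\kappa$. At the image of $(s,\theta)$ we define
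\[ g=\Phi\big(s+i\ell_0+i\theta(H-2\ell_0)\big). \]
This agrees with the previous definition along $y=f_0$.

Before the shear, the Jacobian matrix in the variables $(s/\ell_0,\theta)$ has entries $O(\kappa)$ and determinant $\tau_B\Delta\approx\tau_B\kappa$. The source cell therefore has area $\approx\tau_B\kappa$, and on it
\[ |Dg|\lesssim d_B/\tau_B,\qquad\det Dg\approx d_B^2/(\tau_B\kappa),\qquad|(Dg)^{-1}|\lesssim\kappa/d_B. \]
Apart from its area, its energy is
\[ \lesssim\kappa\,d_B^p\tau_B^{1-p}+(\tau_B\kappa)^{1+a}d_B^{-2a}+d_B^2(\kappa/d_B)^q. \]
By \eqref{eq:exp}, the first two terms together are
\[ \lesssim\kappa\,d_B^p\big(t_0^{1-p}+t_1^{1-p}\big)+d_B^2(\kappa/d_B)^{q_0}. \]
Finally $d_B^pt_j^{1-p}\lesssim\int_{\psi_j(I)}|\gamma_j'|^p$ by Lemma~\ref{lem:cells} and H\"older's inequality. Summing over $B$ gives a quantity bounded as in \eqref{eq:ring}.

\subsubsection{The inner cells}

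The mirror image of the construction for the outer cells gives a $1$-Lipschitz function $\tilde f_0\leq\kappa$ and an orientation reversing map $\tilde g$ on $\{0\leq y\leq\tilde f_0\}$. It satisfies the same estimates, and
\[ \tilde g(x,0)=\gamma_1(x),\qquad\tilde g(x,\tilde f_0(x))=\Phi\big(X_1^{-1}(x)+i(H-\ell_0)\big). \]
Set $F(x)=F_1(x)+\tilde f_0(x-2\kappa)$, and $g(x,y)=\tilde g(x-2\kappa,F(x)-y)$ for $F_1\leq y\leq F$. The three definitions match along the common curves, and $g$ has all the required properties. \qed

\part{Lower semicontinuity and relaxation}\label{part:lsc}

\section{Statement}\label{sec:statement}

We give the hypotheses on the density and state the main results.

Let $W:\R^{2\times2}\to\R\cup\{+\infty\}$ be continuous on $\{\det A>0\}$ and equal to $+\infty$ elsewhere. Assume that, for some $p\geq2$, $q\geq2$, $a>0$ and $C_W\geq1$,
\begin{equation}\label{eq:growth}
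C_W^{-1}\Lambda-C_W\leq W\leq C_W\Lambda.
\end{equation}
Let $\Omega\subset\R^2$ be non-empty, open and bounded, and let $I(u)=\int_\Omega W(Du)$.

\begin{definition}\label{def:qc}
The \emph{quasiconvex envelope} of $W$ is
\[ QW(A)=\inf_\varphi\frac1\pi\int_\D W(A+D\varphi), \]
where $\varphi:\C\to\C$ ranges over the Lipschitz maps vanishing outside $\D$. The density $W$ is \emph{quasiconvex} if $QW=W$.
\end{definition}

\begin{lemma}\label{lem:QW}
The function $QW$ satisfies \eqref{eq:growth} and is upper semicontinuous on $\{\det A>0\}$.
\end{lemma}
\begin{proof}
In Section~\ref{app:QW}.
\end{proof}

\begin{theorem}[Lower semicontinuity]\label{thm:lsc}
Under \eqref{eq:growth}, the functional $I$ is sequentially weakly lower semicontinuous on $W^{1,p}(\Omega;\R^2)$ if and only if $W$ is quasiconvex.
\end{theorem}

\begin{corollary}[Existence of minimizers]\label{cor:exist}
Assume moreover that $W$ is quasiconvex and that $\Omega$ is a connected Lipschitz domain. Let $\partial_1\Omega\subset\partial\Omega$ have positive length, let $u_0\in W^{1,p}(\Omega;\R^2)$ satisfy $I(u_0)<\infty$, and let $L$ be a continuous linear form on $W^{1,p}(\Omega;\R^2)$. Then $I-L$ attains its minimum among the maps equal to $u_0$ on $\partial_1\Omega$.
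\end{corollary}

Both follow from the next theorem, in which $W$ is not assumed quasiconvex.

\begin{theorem}[Relaxation]\label{thm:relax}
Assume \eqref{eq:growth} and let $u\in W^{1,p}(\Omega;\R^2)$.
\begin{enumerate}
\item\label{it:lower} If $u_k\rightharpoonup u$ in $W^{1,p}$, then $\liminf I(u_k)\geq\int_\Omega QW(Du)$.
\item\label{it:upper} There is a sequence $u_k\rightharpoonup u$ in $W^{1,p}$, with $u_k-u$ compactly supported in $\Omega$, such that $I(u_k)\to\int_\Omega QW(Du)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The hypothesis covers the densities comparable to $1+|A|^p+(\det A)^{-a}$ when $2/p+1/a\leq1$. For every $a>0$, it also covers those comparable to
\[ 1+|A|^2+|A|^2/\det A+(\det A)^{-a}, \]
where the third term is the isochoric neo-Hookean energy. We prove nothing in dimension three, nor for growths that do not control the distortion, nor for volumetric terms growing faster than $|A|^p$.
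\end{remark}

Adding a constant to $W$, we assume from now on that $W\geq0$. In estimates involving $W$, constants may depend on $C_W$.

\section{Cutting off}\label{sec:cut}

In this section a map close to a linear one is joined to it across a thin annulus, on either side of a circle.

\begin{proposition}\label{prop:cut}
Let $v_j$ and $A$ be as in Lemma~\ref{lem:inj}, and let $1/2\leq\rho<1$. For $j$ large there are radii $r_j\in(\rho,(1+\rho)/2)$, numbers $\eta_j\to0$, and maps of locally finite energy $v_j^{\mathrm{in}}$ on $\D$ and $v_j^{\mathrm{out}}$ on $\C$, such that:
\begin{enumerate}
\item $v_j^{\mathrm{in}}=v_j$ for $|z|\geq r_j$ and $v_j^{\mathrm{in}}=A$ for $|z|\leq r_j-\eta_j$, and $v_j^{\mathrm{in}}$ maps $\D_{r_j}$ homeomorphically onto $v_j(\D_{r_j})$;
\item $v_j^{\mathrm{out}}$ is a homeomorphism of $\C$, equal to $v_j$ for $|z|\leq r_j$ and to $A$ for $|z|\geq r_j+\eta_j$;
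\item the energies of $v_j^{\mathrm{in}}$ on $\{r_j-\eta_j<|z|<r_j\}$ and of $v_j^{\mathrm{out}}$ on $\{r_j<|z|<r_j+\eta_j\}$ tend to $0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Composing with $A^{-1}$, we may assume that $A$ is the identity. Fix $\rho'\in((1+\rho)/2,1)$. By Lemma~\ref{lem:inj}, for $j$ large the map $h=v_j$ is injective on $\D_{\rho'}$ and satisfies $|h(z)-z|\leq\eps$ there, where $\eps=\eps_j>0$ tends to $0$.

Let $C_1$ be a large constant. The integral over $r\in(\rho,(1+\rho)/2)$ of
\begin{equation}\label{eq:slice}
\eps\int_{|z|=r}|Dh|^p+E\big(h;\{\,\big||z|-r\big|<C_1\eps\}\big)
\end{equation}
is $O(\eps)$. We can thus choose $r=r_j$ so that \eqref{eq:slice} tends to $0$ and $h$ is of class $W^{1,p}$ on the circle. We rescale so that $r=1$, which changes $\eps$ by a factor at most $2$.

Consider the ring $\cA$ bounded by
\[ \gamma_0(x)=h(e^{2\pi ix}),\qquad\gamma_1(x)=(1-2\eps)e^{2\pi ix}. \]
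It is essential in the annulus $1-2\eps\leq|z|\leq1+\eps$. So $H\leq1$, the area of $\cA$ is $O(\eps)$, and $d_B\lesssim\eps$ for every cell.

Let $\Theta$ be a continuous determination of $\arg\Phi/2\pi$ on the closed strip. Choose the lifts so that $\psi_1(s)=\Theta(s+iH)$ and $|\psi_0-\Theta|\lesssim\eps$ on $\R$. Along each crosscut $\omega_B$, the function $\Theta$ varies by $O(d_B)$. Hence $t_B\lesssim d_B$ for the inner cells and $t_B\lesssim\eps$ for the outer ones. The crosscuts of the middle cells then give $|\psi_1-\psi_0|\lesssim\eps$. We may therefore take $\kappa=C\eps$ with $C\geq1$ a constant.

A crosscut joining the two curves has length at least $\eps$, so $t_B\lesssim d_B$ for the middle cells as well. For an outer cell, the arc of the unit circle parametrized by $\psi_0([\xi_-,\xi_+])$ has length $O(\eps)$, and so is comparable to its chord. Thus
\[ t_B\lesssim\big|h^{-1}(\Phi(\xi_+))-h^{-1}(\Phi(\xi_-))\big|. \]
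Let $V$ be the image under $h$ of the annulus $\big||z|-1\big|<C_1\eps$. If $C_1$ is large enough, \eqref{eq:osc} gives $t_B/d_B\lesssim M$ on $\Phi(B)$. By \eqref{eq:max} and \eqref{eq:ring}, the map $g$ of Proposition~\ref{prop:ring} has energy bounded by a constant times the sum of $\eps$ and \eqref{eq:slice}.

We transport $g$ to the disk by $z=e^{2\pi i(x+iy)}$, which has bounded distortion for $0\leq y\leq10\kappa$. It remains to fill the inner disk. Define $y_1$ by $e^{-2\pi y_1}=1-2\eps$. In the coordinates $(x,y)$ on both sides, use the identity for $y\geq10\kappa$, and for $\theta\in[0,1]$ the map
\[ \big(x,\ (1-\theta)F(x)+10\kappa\theta\big)\longmapsto\big(x-2\kappa(1-\theta),\ (1-\theta)y_1+10\kappa\theta\big). \]
Since $F\leq5\kappa$, $y_1\leq5\kappa$ and $F$ is $4$-Lipschitz, this map is uniformly bi-Lipschitz. It matches $g$ along $y=F(x)$, and it is used on a set of area $O(\eps)$. This defines $v_j^{\mathrm{in}}$.

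The construction only used $h$ in a thin annulus around the unit circle, where $z\mapsto1/z$ has bounded distortion. Applying it to $z\mapsto1/h(1/z)$ and conjugating back gives $v_j^{\mathrm{out}}$.
\end{proof}

\section{Filling a disk}\label{sec:fill}

The bricks of Proposition~\ref{prop:ring} may occupy very little area. In the previous section the remaining source area went to a large round disk. The image of a general disk contains no such region, and we replace it by a winding band.

\subsection{Bands}

Let $Y$ be a Jordan domain. Its \emph{Whitney squares} \cite{St} are closed dyadic squares $Q$ that tile $Y$ and satisfy $\diam Q\leq\dist(Q,\partial Y)\leq4\diam Q$. Squares that touch have comparable sides, and the dilated squares $\frac98Q$ have bounded overlap.

\begin{lemma}\label{lem:band}
Let $\cQ$ be a finite non-empty family of Whitney squares with connected union. Let $K$ be the union of the Whitney squares that meet a square of $\cQ$. There are trapezoids $P_1,\dots,P_m\subset K$, of diameters $d_i$, and an orientation preserving homeomorphism from $[0,m]\times[0,1]$ onto $R=\bigcup P_i$, such that:
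\begin{enumerate}
\item it sends $[i-1,i]\times[0,1]$ onto $P_i$, with derivative $O(d_i)$ and inverse derivative $O(1/d_i)$;
\item each $P_i$ lies in a Whitney square of side $\approx d_i$, each Whitney square contains a bounded number of the $P_i$, and each square of $\cQ$ contains at least one;
\item\label{it:flat} for some universal $c_0>0$, two points of $\partial R$ at distance $\delta\leq c_0d_i$, one of which is in $P_i$, are joined by an arc of $\partial R$ of length $O(\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In Section~\ref{app:band}.
\end{proof}

\subsection{The replacement}

\begin{proposition}\label{prop:fill}
There is a constant $C_2$ such that the following holds. Let $h$ be injective of finite energy on a neighbourhood of $\overline D$, where $D=D(z,r)$, and of class $W^{1,p}$ on $\partial D$. Let $Y=h(D)$. Assume that the image of $h$ contains an open set $V$ which contains the $(C_2\diam Y)$-neighbourhood of $Y$, and define $M$ as in Section~\ref{sec:def}.

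Then there is an injective map $g$ of finite energy, with $g=h$ outside $D$ and $g(D)=Y$, such that
\begin{equation}\label{eq:fill}
E(g;D)\lesssim\cE:=r\int_{\partial D}|\partial_\tau h|^p+E(h;D)+\int_YM^q,
\end{equation}
where $\partial_\tau$ is the tangential derivative. The map $g$ is bi-Lipschitz near every point of $D$, and near every point of $\partial D$ near which $h$ is bi-Lipschitz.
\end{proposition}
\begin{proof}
Scaling the source and the target by the same factor, we assume $D=\D$. Let $\gamma_0(x)=h(e^{2\pi ix})$. Every disk to which we apply \eqref{eq:osc} is centred in $\overline Y$ and has radius $\lesssim\diam Y$, and this fixes $C_2$. Note that $(\diam Y)^p\lesssim\cE$ and $|Y|\lesssim\cE$.

\loctitle{Step 1: choice of the squares.}

Choose $\rho\in(1/2,3/4)$ such that the curve $h(\partial\D_\rho)$ has length $L\lesssim\int_\D|Dh|$. Let $Z=h(\D_\rho)$ and $\delta=c|Z|/L$, with $c$ a small constant. By the isoperimetric inequality, $\delta\leq L$. By Fubini's theorem, some family of horizontal lines with spacing $\delta$ meets $Z$ in a set of length at most $L/c$. The union $G$ of this set and of $\partial Z$ is a connected compact subset of $\overline Z$, of length $\lesssim L$.

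Let $\cQ$ be the family of the Whitney squares of $Y$ that meet $G$. A Whitney square that meets $Z$ but not $G$ is contained in $Z$ and has side less than $\delta$. It thus lies within distance $O(\delta)$ of $\partial Y$, hence of $\partial Z$. Such squares have total area $O(\delta L)$, which is at most $|Z|/2$ if $c$ is small. So the squares of $\cQ$ have total area at least $|Z|/2$.

For $Q\in\cQ$, either $\frac98Q$ contains $G$, or it contains a part of $G$ of length $\gtrsim\diam Q$. The first case occurs a bounded number of times. So the diameters of these squares add up to $O(L+\diam Y)$.

Let $K$, $R$, $P_i$ and $d_i$ be given by Lemma~\ref{lem:band}, and put $S_1=\sum d_i$ and $S_2=\sum d_i^2$. What precedes, together with Jensen's inequality for $|Z|=\int_{\D_\rho}\det Dh$, gives
\begin{equation}\label{eq:S}
S_1^p\lesssim\cE,\qquad S_2^{-a}\lesssim|Z|^{-a}\lesssim\cE.
\end{equation}

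Each Whitney square $Q\subset K$ is within distance $O(\diam Q)$ of both $G$ and $\partial Y$. The preimages of these two sets under $h$ are at distance at least $1/4$. By \eqref{eq:osc},
\begin{equation}\label{eq:deep}
M(y)\gtrsim1/\diam Q\qquad\text{if }Q\subset K\text{ and }\dist(y,Q)\lesssim\diam Q.
\end{equation}
In particular
\begin{equation}\label{eq:sumd}
\sum d_i^{2-q}\lesssim\cE,\qquad\sum d_i^{2-q_0}\leq\sum\big(d_i^2+d_i^{2-q}\big)\lesssim\cE.
\end{equation}

\loctitle{Step 2: the map onto the band.}

The numbers
\[ \min\big(d_i^{1+\beta},\,d_i/S_1\big)+d_i^2/S_2 \]
have a sum between $1$ and $2$. Let $\mu_i$ be proportional to them, with sum $1$. Rescale the first coordinate in Lemma~\ref{lem:band} so that $P_i$ corresponds to a rectangle of width $\mu_i$. This gives a homeomorphism $b:[0,1]^2\to R$. On the $i$-th rectangle,
\[ |Db|\lesssim d_i/\mu_i,\qquad\det Db\approx d_i^2/\mu_i,\qquad|(Db)^{-1}|\lesssim1/d_i. \]
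By \eqref{eq:exp},
\[ d_i^p\mu_i^{1-p}\lesssim d_i^{2-q_0}+d_iS_1^{p-1},\qquad\mu_i^{1+a}d_i^{-2a}\lesssim d_i^{2-q_0}+d_i^2S_2^{-1-a}. \]
Summing and using \eqref{eq:S} and \eqref{eq:sumd}, we find that $b$ has energy $\lesssim\cE$.

Let $\gamma_1$ be the composition of $b$ with the constant speed parametrization of $\partial[0,1]^2$ by $\R/\Z$. Then
\[ \int_0^1|\gamma_1'|^p\lesssim\sum d_i^p\mu_i^{1-p}\lesssim\cE. \]
Along $\partial R\cap P_i$, the derivative of $\gamma_1^{-1}$ is $O(1/d_i)$.

\loctitle{Step 3: the spans.}

Let $\cA=Y\setminus R$. The band has diameter at least $d_1$ and lies within distance $O(d_1)$ of $\partial Y$. By Teichm\"uller's modulus theorem (\cite{Ah}, Chapter~III), $H$ is bounded by a universal constant. The spans of the outer and inner cells are at most $1$. Each $\psi_j(s)-s$ has oscillation less than $1$, so the lifts can be chosen with $|\psi_1-\psi_0|\leq2$. We take $\kappa=2$, and claim that for every cell
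\begin{equation}\label{eq:claim}
t_B/d_B\lesssim M\quad\text{on }\Phi(B).
\end{equation}
Let $N_B$ be a disk centred in $\Phi(B)$, of radius a sufficiently large constant times $d_B$. By \eqref{eq:osc}, the claim holds for $B$ whenever
\begin{equation}\label{eq:span}
t_B\lesssim\diam h^{-1}(N_B).
\end{equation}
There are three cases.

\emph{(a) The crosscut $\omega_B$ meets both $\partial Y$ and $K$.} This includes all middle cells. It meets a square $Q\subset K$, and $\diam Q\leq\dist(Q,\partial Y)\lesssim d_B$. So $N_B$ meets both $G$ and $\partial Y$, and $\diam h^{-1}(N_B)\geq1/4$. As $t_B\leq2$, we get \eqref{eq:span}.

\emph{(b) The cell is outer and $\omega_B$ avoids $K$.} The subdomain of Lemma~\ref{lem:cells}\eqref{it:cut} is disjoint from $R$. It is therefore disjoint from the connected set $K$, which contains $G$. Its preimage $O\subset\D$ is disjoint from $\partial\D_\rho$. It is bounded by the crosscut $h^{-1}(\omega_B)$ and by an arc of $\partial\D$ of length at least $2\pi t_B$.

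Let $\lambda$ be the diameter of $h^{-1}(\omega_B)$. If $\lambda\geq1/4$, then \eqref{eq:span} is clear. Otherwise, remove from $\D$ the closed disk of radius $\lambda$ centred at an endpoint of this crosscut. What remains is connected, avoids the crosscut and contains $\partial\D_\rho$, so it is disjoint from $O$. Hence $O$ lies in the removed disk and $t_B\lesssim\lambda$. Again we get \eqref{eq:span}.

\emph{(c) The cell is inner.} An endpoint of $\omega_B$ lies in some $P_i$. Let $c_1$ be a small constant. If $d_B\geq c_1d_i$, then $N_B$ meets $G$ and $\partial Y$, and we conclude as in (a).

If $d_B<c_1d_i$, then by Lemma~\ref{lem:band}\eqref{it:flat} the endpoints of $\omega_B$ are joined by an arc of $\partial R$ of length $O(d_B)$. With $\omega_B$ it forms a Jordan curve that is too small to surround $R$ or to reach $\partial Y$. This curve thus bounds a subdomain of $\cA$, so the short arc is the image of $[\xi_-,\xi_+]+iH$. By Step~2, $t_B\lesssim d_B/d_i$, and \eqref{eq:deep} gives \eqref{eq:claim}.

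In both subcases of (c) we also have $t_B/d_B\lesssim1/\min_id_i$.

\loctitle{Step 4: assembly.}

By \eqref{eq:claim}, the map of Proposition~\ref{prop:ring} has energy $\lesssim\cE$. Transport it by $z=e^{2\pi i(x+iy)}$, which has bounded distortion for $0\leq y\leq10$. This defines $g$ on $e^{-2\pi F(x)}\leq|z|\leq1$.

The rest of $\D$ is star-shaped, with a uniformly Lipschitz radius bounded below. Send its boundary point of argument $2\pi x$ to the point of parameter $x-2\kappa$ on $\partial[0,1]^2$, and extend radially from the two centres. This is a uniformly bi-Lipschitz map onto $[0,1]^2$, and we define $g$ there as its composition with $b$.

We obtain a homeomorphism $\overline\D\to\overline Y$ that agrees with $h$ on $\partial\D$ and satisfies \eqref{eq:fill}. Extended by $h$, it is continuous and of class $W^{1,p}$ on both sides of the circle, hence across it.

The curve $\gamma_1$ is Lipschitz and $t_B/d_B$ is bounded over the inner cells. By \eqref{eq:pointwise}, $Dg$ and its inverse are bounded near $g^{-1}(\partial R)$. So $g$ is locally bi-Lipschitz in $\D$.

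Finally, suppose that $h$ is bi-Lipschitz near $z_0\in\partial\D$. A brick that comes close to $z_0$ has a high level. So its arc $\psi_0(3I)$ is close to $z_0$, and $N_B$ is close to $h(z_0)$. For these bricks $\gamma_0'$ is bounded, and so is $t_B/d_B$ by \eqref{eq:span}. By \eqref{eq:pointwise}, the Sobolev maps $g$ and $g^{-1}$ have bounded derivatives near $z_0$ and $h(z_0)$ respectively.
\end{proof}

\section{The density argument}\label{sec:density}

Definition~\ref{def:qc} only involves Lipschitz test maps, whereas the cut-off produces maps of finite energy. In this section we close the gap. This is an approximation question in the spirit of Ball and Evans (see \cite{He}), which we need for maps that are linear outside a compact set.

\subsection{Affine patches}

\begin{lemma}\label{lem:patch}
Let $u$ have finite energy on a bounded open set $U$. Let $\tilde W$ be a Borel function with $0\leq\tilde W\lesssim\Lambda$, and let $\eta>0$. There are a map $v$ of finite energy and finitely many disjoint open disks $B_i\Subset U$, on which $v$ is affine with derivative $A_i$, such that $v-u$ has compact support, $\sup|v-u|\leq\eta$, and
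\[ E\Big(v;U\setminus\bigcup B_i\Big)\leq\eta,\qquad\sum|B_i|\,\tilde W(A_i)\leq\int_U\tilde W(Du)+\eta. \]
If $u$ is injective, then $v$ is injective and has the same image.
\end{lemma}
\begin{proof}
Fix a small $\theta>0$. Almost every $z\in U$ is a point of differentiability of $u$ at which $A=Du(z)$ has positive determinant, and a Lebesgue point of $\Lambda(Du)$ and $\tilde W(Du)$. At such a point the maps $x\mapsto(u(z+rx)-u(z))/r$ have bounded energies on $\D$ and tend to $A$ as $r\to0$.

Apply Proposition~\ref{prop:cut} with $\rho=1-\theta/2$. For every small $r$, it provides a modification $v$ of $u$, compactly supported in $D(z,r)$, which is affine with derivative $A$ on $B=D(z,(1-\theta)r)$. The annulus $D(z,r)\setminus B$ has relative area at most $2\theta$. Outside the transition layer, $v$ is either affine or equal to $u$ there. The Lebesgue point property therefore gives, for $r$ small,
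\[ E(v;D(z,r)\setminus B)\leq4\theta\,E(u;D(z,r)),\qquad|B|\,\tilde W(A)\leq\int_{D(z,r)}(\tilde W(Du)+\theta). \]
Also $|v-u|\leq\diam u(D(z,r))\leq\eta$. By Vitali's covering theorem, finitely many disjoint disks of this kind cover $U$ up to a set on which $u$ has energy at most $\theta$. We modify $u$ in each of them, having chosen $\theta$ small enough.
\end{proof}

\subsection{Test maps of finite energy}

\begin{proposition}\label{prop:test}
Let $h$ be a homeomorphism of $\C$ of locally finite energy, equal to a linear map $A$ outside a compact subset of $\D$. Then $\int_\D W(Dh)\geq\pi\,QW(A)$.
\end{proposition}
\begin{proof}
Let $\eta>0$ and let $v$ be given by Lemma~\ref{lem:patch} with $U=\D$ and $\tilde W=W$. Then
\[ \int_\D W(Dv)\leq\int_\D W(Dh)+C\eta. \]
The map $v$ is locally bi-Lipschitz outside a compact set $\Sigma\subset\D\setminus\bigcup B_i$. Choose an open set $O$ with $\Sigma\subset O\Subset\D$ and $E(v;O)\leq2\eta$, and put $V=v(O)$.

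For a small $r>0$, consider the points of $r\Z^2$ within distance $r$ of $\Sigma$. The disks of radius $r$ centred at these points cover $\Sigma$. Split the points into $25$ classes modulo $5r\Z^2$. Within one class, the closed disks of radius $2r$ are disjoint.

We define homeomorphisms $v_0=v,v_1,\dots,v_{25}$ by treating one class at a time. For each point $z$ of the current class, choose $r_z\in(r,2r)$ such that $v_k$ is of class $W^{1,p}$ on $\partial D(z,r_z)$ and
\[ r_z\int_{\partial D(z,r_z)}|\partial_\tau v_k|^p\lesssim\int_{D(z,2r)}|Dv_k|^p. \]
Let $v_{k+1}$ be obtained from $v_k$ by applying Proposition~\ref{prop:fill} in all the disks $D(z,r_z)$.

The hypothesis on $V$ holds at every step if $r$ is small enough. Indeed $v_k^{-1}\circ v_{k+1}$ moves points by at most $4r$, so $v_k(D(z,2r))\subset v(D(z,102r))$. These sets are uniformly small and close to the compact set $v(\Sigma)\subset V$. Moreover all the disks lie in $O$, so $v_k(O)=V$ for all $k$.

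The disks of one class have disjoint images. Summing \eqref{eq:fill} and using \eqref{eq:max} therefore gives $E(v_{k+1};O)\lesssim E(v_k;O)$. Hence $E(v_{25};O)\lesssim\eta$.

Each step makes the map bi-Lipschitz near the points of the treated disks, and keeps it bi-Lipschitz near every point where it already was. So $v_{25}$ is locally bi-Lipschitz everywhere. It equals $A$ outside $\D$, and $v_{25}-A$ is thus admissible in Definition~\ref{def:qc}. Since $W\geq0$,
\[ \pi\,QW(A)\leq\int_\D W(Dv)+C_WE(v_{25};O)\leq\int_\D W(Dh)+C'\eta. \]
Let $\eta\to0$.
\end{proof}

\section{Conclusion}\label{sec:end}

We now prove the statements of Section~\ref{sec:statement}.

\subsection{The lower bound in Theorem~\ref{thm:relax}}

We may assume that $I(u_k)$ has a finite limit and that the measures $W(Du_k)\,dx$ converge weakly to a measure $\nu$ on $\Omega$. Let $n$ be the density of the absolutely continuous part of $\nu$. Since $\lim I(u_k)\geq\int_\Omega n$, it is enough to show that $n\geq QW(Du)$ almost everywhere.

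For almost every $z$, the ratio $\nu(\overline{D(z,r)})/\pi r^2$ tends to $n(z)<\infty$ as $r\to0$, and the maps $x\mapsto(u(z+rx)-u(z))/r$ tend to $A=Du(z)$ in $L^1(\D)$. Fix such a point. As $u_k\to u$ in $L^1_\loc$, a diagonal extraction gives radii $\sigma_j\to0$ and indices $k_j$ such that the maps
\[ v_j(x)=\frac{u_{k_j}(z+\sigma_jx)-u(z)}{\sigma_j} \]
tend to $A$ in $L^1(\D)$ and satisfy $\limsup\int_\D W(Dv_j)\leq\pi n(z)$.

By \eqref{eq:growth} their energies are bounded, so $\det A>0$ by Lemma~\ref{lem:inj}. Let $\rho\in[1/2,1)$. Proposition~\ref{prop:test} applies to the maps $v_j^{\mathrm{out}}$ of Proposition~\ref{prop:cut}, and gives
\[ \pi\,QW(A)\leq\int_\D W(Dv_j^{\mathrm{out}})\leq\int_\D W(Dv_j)+\pi(1-\rho^2)W(A)+o(1). \]
Letting $j\to\infty$ and then $\rho\to1$, we get $QW(A)\leq n(z)$. \qed

\subsection{The upper bound in Theorem~\ref{thm:relax}}

If $\int_\Omega QW(Du)=\infty$, take $u_k=u$. Otherwise $u$ has finite energy, by Lemma~\ref{lem:QW}. Apply Lemma~\ref{lem:patch} with $\tilde W=QW$ and $\eta=1/k$.

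For each $i$, choose a Lipschitz test map $\varphi_i$ whose mean energy in Definition~\ref{def:qc} is at most $QW(A_i)+\eta$. Fill $B_i$, up to a null set, with disjoint small disks $D(z,r)$, and on each of them add $r\varphi_i((\cdot-z)/r)$ to $v$. If the disks are small enough, the resulting map $u_k$ satisfies $\sup|u_k-u|\leq2/k$, and
\[ I(u_k)\leq\int_\Omega QW(Du)+C/k, \]
where $C$ depends on $|\Omega|$. By \eqref{eq:growth} the sequence is bounded in $W^{1,p}$, so it converges weakly to $u$. The lower bound then shows that $I(u_k)\to\int_\Omega QW(Du)$. \qed

\subsection{Theorem~\ref{thm:lsc} and Corollary~\ref{cor:exist}}

If $W$ is quasiconvex, point~\eqref{it:lower} of Theorem~\ref{thm:relax} is the lower semicontinuity of $I$. Conversely, if $I$ is lower semicontinuous, point~\eqref{it:upper} applied to a linear map $A$ gives $W(A)\leq QW(A)$.

In the corollary, a minimizing sequence is bounded in $W^{1,p}$ by \eqref{eq:growth} and Poincar\'e's inequality. A weak limit of a subsequence satisfies the boundary condition, and it is a minimizer by Theorem~\ref{thm:lsc}. \qed

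\section{Appendix}

We gather here the three verifications that were postponed.

\subsection{Proof of Lemma~\ref{lem:inj}}\label{app:inj}

The maps $v_j$ are bounded in $W^{1,2}(\D)$ and converge weakly to $A$. Being open, they satisfy the maximum principle. Hence, for $D(z,r')\subset\D$ and $r<r'$,
\[ \big(\diam v_j(D(z,r))\big)^2\log(r'/r)\lesssim\int_\D|Dv_j|^2. \]
They are thus equicontinuous on compact sets, and the convergence is locally uniform.

Let $\chi\geq0$ be smooth with compact support in $\D$ and integral $1$. By the distributional continuity of the Jacobian, $\int\chi\det Dv_j\to\det A$. By Jensen's inequality,
\[ \Big(\int\chi\det Dv_j\Big)^{-a}\leq\int\chi\,(\det Dv_j)^{-a}, \]
and the right-hand side is bounded. So $\det A>0$.

Let $\rho<\rho'<1$. For $j$ large, the curve $v_j(\partial\D_{\rho'})$ winds once around every point of $v_j(\D_\rho)$. By the factorization of \cite{IS} and the argument principle, such a point has exactly one preimage in $\D_{\rho'}$. \qed

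\subsection{Proof of Lemma~\ref{lem:QW}}\label{app:QW}

We have $\Lambda(A)=1+|A|^p+|A|^q(\det A)^{1-q}+(\det A)^{-a}$, which is a convex function of $(A,\det A)$. For every test map $\varphi$, the mean of $\det(A+D\varphi)$ on $\D$ is $\det A$. Jensen's inequality therefore gives the lower bound in \eqref{eq:growth} for $QW$. The upper bound holds because $QW\leq W$.

Let $\varphi$ be a test map for $A$ with finite energy. Then $A'A^{-1}\varphi$ is a test map for $A'$. By dominated convergence,
\[ \int_\D W\big(A'A^{-1}(A+D\varphi)\big)\longrightarrow\int_\D W(A+D\varphi)\qquad\text{as }A'\to A. \]
This gives the upper semicontinuity. \qed

\subsection{Proof of Lemma~\ref{lem:band}}\label{app:band}

Triangulate each Whitney square by joining its centre to all the corners of Whitney squares that lie on its boundary. Let $T$ be a spanning tree of the graph formed by the edges contained in $\bigcup\cQ$. Pass to the barycentric subdivision, in which $T$ is a full subcomplex. Let $\phi$ be the function, affine on each triangle, that equals $1$ at the vertices lying on $T$ and $0$ at the other vertices.

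For $0<c<1$, the set $\{\phi\geq c\}$ is a regular neighbourhood of the tree, hence a closed disk \cite{RS}. So $\{1/3\leq\phi\leq2/3\}$ is an annulus, and it is contained in $K$. It meets each triangle on which $\phi$ is not constant in a trapezoid, and these trapezoids form a cycle. The centre of each square of $\cQ$ is on $T$, so that square contains several of them.

Discard one trapezoid and number the others in order. Send the segment $[i-1,i]\times\{\theta\}$ affinely onto $P_i\cap\{\phi=(1+\theta)/3\}$, the direction of the numbering being chosen to preserve the orientation. These maps agree on the common sides and define a homeomorphism onto $R$.

Up to similarity, there are only finitely many possibilities for the triangles near a given $P_i$, for the values of $\phi$ on them, and for the position of the discarded trapezoid. All the uniform bounds follow. \qed

\end{document}
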